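# Characteristic-free reduction of blocks of $p$-adic groups to finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a non-archimedean local field of residual characteristic $p$. We decompose its category of smooth representations over $\overline{\mathbb Z}[1/p]$ according to wild data. We show that, like the depth-zero category, each factor is glued from finite groups along Harish-Chandra restriction. Nothing is assumed about $p$ or ramification. A canonical extension, which exists for every $p$, takes the place of the Heisenberg-Weil representation. As applications, we describe the blocks over $\overline{\mathbb Z}[1/p]$ and $\overline{\mathbb Z}_\ell$ and prove that they fall into finitely many Morita classes.

## Introduction

### 0.1. Background

Yu's construction [Yu01] assembles a supercuspidal representation from a wild piece, living on a pro-$p$ group, and a cuspidal representation of a finite reductive group. A Heisenberg-Weil representation joins the two. Takaya [Tak26] builds its twisted version uniformly in $p$ for tame data without symmetric ramified roots.

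This separation into a wild piece and a finite piece is expected to govern the whole category of smooth representations, even over $\Lambda=\overline{\mathbb Z}[1/p]$. This is the reduction to depth zero proposed by Dat [Dat17]. It is known for inner forms of $\mathrm{GL}_n$ [Chi18] and for tame groups when $p$ does not divide the order of the Weyl group [DF26]. For classical groups with $p\ne2$, the blocks over $\Lambda$ are determined in [HKSS24]. Each of these works starts from an explicit exhaustive list of types. The constructions available for small $p$ ([FS25], [Tak26], [LNY26], [Fam26]) do not provide such a list.

We carry out a reduction to finite groups for every $G$ and every $p$, without using a list.

### 0.2. The wild decomposition

Let $x$ be a point of the building of a Levi subgroup $M$, and let $t>0$. Each irreducible representation $\mu$ of $M_{x,t}$ determines an irreducible representation $i_M(\mu)$ of $G_{x,t}$, whose invariants under two opposite unipotent radicals are both $\mu$. We call $\mu$ *cuspidal* if no unipotent radical in $M$ fixes a nonzero vector. A representation is *good* if, at every level of the Moy-Prasad filtration, its constituents arise in this way from cuspidal ones.

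A *wild class* $\mathfrak w$ is a conjugacy class of triples $(M,x,\mu)$, where $x$ is a point of the reduced building of $M$ and $\mu$ is a good cuspidal representation of $M_{x,0+}$. Let $R$ be any commutative $\Lambda$-algebra.

**Theorem 1** (Theorem 3.2). *We have $\mathrm{Rep}_R(G)=\prod_{\mathfrak w}\mathrm{Rep}_R^{\mathfrak w}(G)$, where $\mathrm{Rep}_R^{\mathfrak w}(G)$ consists of the representations generated by the isotypic parts for the $i_M(\mu)$ of class $\mathfrak w$.*

### 0.3. Reduction to finite groups

Let $\eta$ be a good representation of $G_{x,0+}$ and let $J$ be its stabilizer in $G_x$. Let $J^+\subset J$ be generated by $G_{x,0+}$ and the groups $J\cap U_{x,0}$, for the unipotent radicals $U$ with $\eta^{U_{x,0+}}\ne0$.

**Theorem 2** (Theorem 4.2). *The finite group $\mathsf J^+=J^+/G_{x,0+}$ has a split BN-pair in characteristic $p$. There is a unique extension $\kappa$ of $\eta$ to $J^+$ such that each of these $J\cap U_{x,0}$ acts trivially on $\eta^{U_{x,0+}}$.*

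The condition on $\kappa$ is modelled on the property of twisted Heisenberg-Weil representations in [Tak26, Section 2.6]. Here $\eta$ may be arbitrarily wild, but the extension is only to $J^+$. Our main result is the following.

**Theorem 3** (Theorems 3.6 and 5.1). *The category $\mathrm{Rep}_R^{\mathfrak w}(G)$ is equivalent to the category of families $(X_\sigma)$ of projective representations of groups $\mathsf J_\sigma=J_\sigma/G_{\sigma,0+}$, equipped with compatible identifications*
$$X_\tau\cong X_\sigma^{\mathsf U}\qquad(\sigma\le\tau).$$
*The indices are cells in finitely many orbits, each $\mathsf J_\sigma$ is finite modulo the center of $G$, and $\mathsf U$ is the unipotent radical of a parabolic subgroup of $\mathsf J_\sigma^+$. As $\mathfrak w$ varies, only finitely many categories occur up to equivalence.*

The last assertion is an analogue of Donovan's conjecture for finite groups: the complexity of a block does not grow with its depth.

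#### 0.3.1. Application to blocks

Let $G_x^1$ be the maximal compact subgroup of $G_x$. An irreducible complex representation $\tau$ of $G_x^1$ with good restriction to $G_{x,0+}$ occurs in a single Bernstein component $\mathfrak s(\tau)$ (Proposition 5.2).

**Theorem 4** (Theorems 5.3 and 5.4). *Let $\Lambda\subset R\subset\mathbb C$, for instance $R=\overline{\mathbb Z}_\ell$ with $\ell\ne p$.*

1. *The blocks of $\mathrm{Rep}_R(G)$ correspond to the classes of Bernstein components under the equivalence relation generated by $\mathfrak s(\tau)\sim\mathfrak s(\tau')$, for $\tau,\tau'$ in one block of some $R[G_x^1]$.*
2. *Every $\Lambda$-block of class $\mathfrak w=[M,x,\mu]$ contains a Bernstein component supported on $M$ itself. If $\mathrm{Stab}_{M_x^1}(\mu)/M_{x,0+}$ has order prime to $p$, then $\mathrm{Rep}_\Lambda^{\mathfrak w}(G)$ is a block.*

For trivial $\mu$, statements of this kind are due to Lanard [Lan23] and Dat-Lanard [DL22].

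**Remark.** We do not prove Dat's conjecture in its full form. Unlike [DF26], we do not realize the groups $\mathsf J_\sigma$ inside a single reductive $p$-adic group, and we do not match wild classes with Langlands parameters. Nor do we list the good cuspidal representations. The proof of Proposition 5.2 shows in passing that supercuspidal representations are compactly induced. We use this only as a tool, since it controls neither extensions nor congruences.

The operation $i_M$ is due to Dat [Dat09] and was developed by Crisp-Meir-Onn [CMO19]. We combine it with the refinement of minimal $K$-types [MP94] and with Serre's complete reducibility [Ser05]. The gluing follows the method of consistent idempotents and coefficient systems of [MS10], [Wan17] and [Lan21].

### The structure of the paper

Section 1 collects preliminaries. Section 2 proves that good representations exist and computes their intertwining. Section 3 decomposes the category and glues its factors. Section 4 studies the finite groups and constructs $\kappa$. Section 5 treats blocks.

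### Notation

Parabolic and Levi subgroups are defined over the local field and identified with their groups of points. The split center of $M$ is $A_M$, and $\bar U$ is the radical opposite to $U$. The ring $\Lambda\subset\mathbb C$ is a Bézout domain.

For a pro-$p$ group $K$, each $\eta\in\mathrm{Irr}(K)$ has a free $\Lambda$-model, and each smooth $RK$-module $V$ equals $\bigoplus_\eta\eta\otimes\mathrm{Hom}_K(\eta,V)$. Thus $\mathrm{Irr}(K)$ is the same over all algebraically closed fields over $\Lambda$. In Sections 1 and 2 we work over any such field. The idempotent of $\eta$ is $e_\eta$, and that of the trivial representation is $e_K$. Representations of $K$ and $K'$ *intertwine* if they share a constituent on $K\cap K'$.

## 1. Preliminaries

### 1.1. Buildings and filtrations

Let $\mathcal B$ be the reduced building and $G_x$ the stabilizer of $x\in\mathcal B$. We use the Moy-Prasad groups $G_{x,t}$ of [KP23, Chapter 13], with the minimal congruent filtration on tori. Put $H_{x,t}=H\cap G_{x,t}$ for a subgroup $H$, and write $H_t$ when $x$ is fixed. We need the following properties.

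- **(MP1)** $G_{x,t}$ is normal in $G_x$, the group $G_{x,0+}$ is pro-$p$, and $[G_{x,0+},G_{x,t}]\subset G_{x,t+}$.
- **(MP2)** Let $x$ lie in the apartment of a maximal split torus with centralizer $Z$. Then $G_{x,t}$ is generated by $Z_t$ and the affine root groups $U_\psi$ with $\psi(x)\ge t$. The filtration $Z_t$ is independent of $x$, and its jumps are rational with bounded denominators. For $t>0$, $G_{x,t}$ is the product, in any order, of its intersections with $Z$ and the root groups. The same factorization holds for unipotent radicals at $t=0$.

For a Levi subgroup $M$ whose building contains $x$, the groups $M_{x,t}$ with $t>0$ form its own Moy-Prasad filtration. So all results for $G$ apply to $M$.

Each point $\xi$ of the boundary $\partial\mathcal B$ has a proper parabolic stabilizer $P_\xi$, with radical $U_\xi$. Let $\Sigma_x$ be the space of directions at $x$, and let $\log:\partial\mathcal B\to\Sigma_x$ be the natural surjection. The space $\Sigma_x$ is CAT(1). Hence geodesics of length $<\pi$ are unique, and local geodesics of length $\le\pi$ are geodesics [BH99, II.1.4].

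A Levi subgroup $M$ is *adapted* to $x$ if it contains a maximal split torus whose apartment contains $x$. It then defines a flat $\mathcal F_M(x)=x+X_*(A_M)_{\mathbb R}$, along which $M_{y,t}$ is constant. The boundary of this flat is $\partial_M=\{\xi: M\subset P_\xi\}$, which $\log$ maps isometrically onto a round sphere $\mathbb S_M$. A point of $\partial_M$ or $\mathbb S_M$ is *regular* if $M$ is a Levi factor of its parabolic. The following facts are standard.

- **(B1)** If $\log\xi$ and $\log\xi'$ are antipodal, the rays from $x$ to $\xi$ and $\xi'$ form a line. Its *Levi* $P_\xi\cap P_{\xi'}$ is adapted. The group $U_{\xi,0}$ permutes such $\xi'$, and hence the adapted Levi factors of $P_\xi$, simply transitively.
- **(B2)** The orbits of $G_{x,0+}$ on $\partial\mathcal B$ are the fibers of $\log$. In (B1), $u\in U_{\xi,0}$ fixes $\log\xi'$ if and only if $u\in U_{\xi,0+}$.
- **(B3)** Let $y\ne x$ lie on the ray from $x$ to $\xi$, and let $P_\xi=MU$ with $M$ adapted. Then $U_{x,t}\subset U_{y,t+}$ and $\bar U_{y,t}\subset\bar U_{x,t+}$. For $y$ near $x$, we have $G_{y,t}=\bar U_{x,t+}M_{x,t}U_{x,t}$ if $t>0$, and $G_{y,0+}=\bar U_{x,0+}M_{x,0+}U_{x,0}$.

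### 1.2. Iwahori decompositions

The first part of the next lemma is essentially [Dat09, Proposition 2.2]; see also [CMO19].

**Lemma 1.1.** *Let $K=UM\bar U$ be an Iwahori decomposition of a pro-$p$ group.*

1. *If $\eta\in\mathrm{Irr}(K)$ has $\eta^U\ne0\ne\eta^{\bar U}$, then both spaces are irreducible $M$-modules, and $e_U$, $e_{\bar U}$ are isomorphisms between them. Each $\mu\in\mathrm{Irr}(M)$ arises from exactly one such $\eta=i(\mu)$. A representation $W$ contains $i(\mu)$ if and only if $e_{\bar U}$ is nonzero on a copy of $\mu$ in $W^U$.*
2. *Let $K$ be normal in $K'=U'M'\bar U'$, compatibly with the decompositions. A $K'$-conjugate of $\eta=i(\mu)$ with nonzero $U$-invariants has the form ${}^{um}\eta$ with $u\in U'$ and $m\in M'$. Its $U$-invariants are ${}^m\mu$.*

*Proof.* (1) An irreducible $M$-submodule $\nu\subset\eta^{\bar U}$ generates $\eta$ under $U$, so $\eta^U=e_U\nu$. This and the symmetric statement give the first claim. Since $K=MU\cdot M\bar U$, Mackey's formula shows that $\mathrm{Hom}_K(\mathrm{Ind}_{MU}^K\mu,\mathrm{Ind}_{M\bar U}^K\mu)$ is one-dimensional. This gives the second claim. For the third, decompose $W$.

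(2) Write the conjugating element as $um\bar u$. The representation ${}^{m\bar u}\eta$ has nonzero $U$-invariants, because $u$ normalizes $U$. Its $\bar U$-invariants are ${}^m\mu$. By (1), it equals ${}^m\eta$. ∎

**Lemma 1.2.** *Let $M$ be adapted to $x$ and let $t>0$. The representation $i(\mu)$ of $G_{x,t}$ does not depend on the parabolic with Levi factor $M$; denote it by $i_M(\mu)$. Moreover:*

1. *$i_M=i_L\circ i_M^L$ for every Levi subgroup $L\supset M$.*
2. *If $s\ge t$ and $\mu'$ is a constituent of $\mu|_{M_s}$, then $i_M(\mu')$ is a constituent of $i_M(\mu)|_{G_s}$.*
3. *$e_{U_{1,t}}\,i_M(\mu)^{U_{2,t}}\ne0$ for the radicals $U_1,U_2$ of any two parabolics containing $M$.*

*Proof.* For nested parabolics, (1) follows by taking invariants in stages. Two adjacent parabolics with Levi factor $M$ lie in a common parabolic and cut out opposite parabolics of its Levi factor $L$. Since $i_M^L$ is symmetric in these two, independence follows.

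Part (2) follows from the criterion in Lemma 1.1(1). For (3), we may shrink both parabolics so that their Levi factor is $M$. Then $U_{1,t}=(U_1\cap\bar U_2)_t(U_1\cap U_2)_t$. Hence $e_{\bar U_{2,t}}e_{U_{1,t}}e_{U_{2,t}}=e_{\bar U_{2,t}}e_{U_{2,t}}$, which is nonzero on $i_M(\mu)$. ∎

We say that $M$, or a line with Levi $M$, *splits* $i_M(\mu)$.

## 2. Good representations

### 2.1. Complete reducibility

Fix $x$ and $t>0$. The level $0+$ is included, since $G_{x,0+}=G_{x,t}$ for small $t$.

**Definition 2.1.** Let $M$ be adapted. A representation $\mu\in\mathrm{Irr}(M_t)$ is *cuspidal* if $\mu^{N_t}=0$ for the radical $N$ of every proper parabolic of $M$. It is *good* if, for every $s\ge t$, the constituents of $\mu|_{M_s}$ have the form $i_L^M(\nu)$ with $L\subset M$ adapted and $\nu$ cuspidal.

By Lemma 1.2, if $\mu$ is good, then $i_M(\mu)\in\mathrm{Irr}(G_{y,t})$ is good for every $y\in\mathcal F_M(x)$. For $\eta\in\mathrm{Irr}(G_{x,t})$, put
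$$\Xi(\eta)=\{\xi\in\partial\mathcal B:\eta^{U_{\xi,t}}\ne0\},\qquad D(\eta)=\log\Xi(\eta).$$
If $M$ splits $\eta$, then $\mathbb S_M\subset D(\eta)$. If $M$ and ${}^uM$ both split $\eta$, where $P=MU$ and $u\in U_0$, then
$$ {}^u\eta\cong\eta. \tag{2.1}$$
Indeed, both sides are split by ${}^uM$, and their $U_t$-invariants agree as $P_t/U_t$-modules.

**Proposition 2.2.** *Let $\eta=i_M(\mu)$ be good with $\mu$ cuspidal, and let $P=MU$.*

(a) *Every $\xi\in\Xi(\eta)$ is an end of a line through $x$ that splits $\eta$.*

(b) *Every $w\in D(\eta)$ lies in $u\mathbb S_M$ for some $u\in U_0$ stabilizing $\eta$.*

(c) *Any two points of $D(\eta)$ lie in $\mathbb S_L$ for some adapted $L$ that splits $\eta$.*

The inductive step rests on the following lemma.

**Lemma 2.3.** *Let $\theta=i_M(\mu)\in\mathrm{Irr}(G_{x,t})$ with $\mu$ cuspidal. Suppose that a constituent $\eta$ of $\theta|_{G_{x,t+}}$ satisfies (c). If $z\in\mathbb S_M$ is regular, $w\in D(\theta)$ and $0<d(z,w)<\pi$, then the geodesic from $z$ to $w$ starts in $\mathbb S_M$.*

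*Proof.* Let $V$ be an irreducible representation of $G_{x,0+}$ containing $\theta$. We have $z,w\in D(\eta)$. Choose $L$ splitting $\eta$, and $\xi_1,\xi_2\in\partial_L$ with directions $z,w$. Write $P_j=P_{\xi_j}=M_jU_j$ with $L\subset M_j$.

By (B2), $V^{U_{1,t}}$ contains a cuspidal irreducible $M_{1,t}$-module $\nu$, and $V^{U_{2,t}}$ contains a vector $v\ne0$. By Lemma 1.1(2), after translating by elements of $P_{1,0+}$ and $P_{2,0+}$, we may assume $e_\eta\nu\ne0$ and $e_\eta v\ne0$.

The group $H=\bar U_{1,t+}M_{1,t}U_{1,t+}$ lies between $G_{x,t+}$ and $G_{x,t}$. By (MP1), it is normal in $G_{x,0+}$. Put $e=e_{\bar U_{1,t+}}e_{U_{1,t+}}$. As $M_1$ splits $\eta$, we have $e\nu\ne0$, so $V$ contains the representation $i(\nu)$ of $H$. All $H$-constituents of $V$ are conjugate to it. By Lemma 1.1(2), every irreducible $M_{1,t}$-submodule of $eV$ is therefore conjugate to $\nu$, and so is cuspidal.

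The $M_{2,t+}$-module $\eta^{U_{2,t+}}$ is irreducible. By Lemma 1.2(3), there is $m\in M_{2,t+}$ with $e\,e_\eta mv\ne0$. Then $emv$ is a nonzero vector of $eV$ fixed by $(U_2\cap M_1)_t$. Cuspidality forces $U_2\cap M_1=1$, that is, $M_1\subset P_2$.

Hence $z,w\in\mathbb S_{M_1}$. Finally, $\mathbb S_{M_1}$ and $\mathbb S_M$ agree near $z$. Indeed, by (B2), the image of the open facet of $\partial\mathcal B$ containing $\xi_1$ is a neighborhood of $z$ in both. ∎

*Proof of Proposition 2.2.* The trivial representation satisfies (c), since two directions lie in a common apartment. By descending induction on the jumps of the filtration, we may assume that Lemma 2.3 applies to $\eta$. If $M=G$, then $D(\eta)$ is empty. Otherwise, let $z\in\mathbb S_M$ be a regular point for $P$.

(a) Let $w=\log\xi$. If $0<d(w,z)<\pi$, the geodesic from $w$ to $z$ ends in $\mathbb S_M$. Prolong it along a great circle of $\mathbb S_M$ to length $\pi$. This gives an antipode of $w$ in $\mathbb S_M\subset D(\eta)$. In the remaining cases, $z$ or $-z$ is such an antipode. Lift the antipode to $\Xi(\eta)$ and apply (B1).

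(b) Lift $w$ to $\xi\in\Xi(\eta)$. Choose a parabolic $P_2\subset P_\xi$ that is minimal among those whose radical fixes a nonzero vector of $\eta$. By (a), an adapted Levi factor $M_2$ of $P_2$ splits $\eta$, and the invariants are cuspidal. Let $z_2\in\mathbb S_{M_2}$ be regular for $P_2$.

The argument of (a), applied to $M_2$, gives an antipode $z'\in D(\eta)$ of $z$ such that $z_2$ lies on a geodesic from $z$ to $z'$. Lifting $z'$ gives an adapted Levi factor $M'={}^uM$ of $P$ that splits $\eta$, with $z,z'\in\mathbb S_{M'}$. By (2.1), $u$ stabilizes $\eta$.

We claim that $z_2\in\mathbb S_{M'}$. This is clear if $z_2$ is $z$ or $z'$. Otherwise, the geodesic starts in $\mathbb S_{M'}$ by Lemma 2.3, and it stays there by uniqueness of geodesics of length $<\pi$. By (B2), we now have $M'\subset{}^kP_2$ for some $k\in G_{x,0+}$. Thus $k\xi\in\partial_{M'}$ and $w\in\mathbb S_{M'}$.

(c) Apply (b) to $P_2$ and the second point. The element $u$ fixes $\xi$, so $u\mathbb S_{M_2}$ contains both points. ∎

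**Corollary 2.4.** *Let $\eta=i_M(\mu)$ be good.*

1. *The representation $\mu$ is good.*
2. *If $\mu$ is cuspidal and an adapted Levi subgroup $M_1$ splits $\eta$, then ${}^gM\subset M_1$ for some $g\in G_{x,0}$. At level $0+$, we can take $g$ to stabilize $\eta$.*

*Proof.* (1) By Lemma 1.2(2), it suffices to show that $\mu$ comes from a cuspidal representation. We may assume that $\mu$ is not cuspidal. Choose a minimal parabolic $Q=LN$ of $M$ with $\mu^{N_t}\ne0$, and fix $P=MU$. By Proposition 2.2(a), an adapted Levi factor $L'$ of $QU$ splits $\eta$. By (B1), we have $L''={}^uL'\subset M$ for some $u\in U_0$.

For each parabolic $L''N''$ of $M$, the group $N''U$ is the radical of a parabolic with Levi factor $L'$. Hence $\mu^{N''_t}=\eta^{(N''U)_t}\ne0$. So $L''$ splits $\mu$, and the invariants are cuspidal by minimality.

(2) We may assume $M_1\ne G$. Let $\xi_1\in\partial_{M_1}$ be regular. By Proposition 2.2(b) and (B2), we have ${}^{ku}M\subset P_{\xi_1}$, where $u$ stabilizes $\eta$ and $k\in G_{x,0+}$. By (B1), some $u_1\in U_{\xi_1,0}$ conjugates the Levi factor containing ${}^{ku}M$ to $M_1$. Take $g=u_1ku$. At level $0+$, the element $k$ stabilizes $\eta$, and then so does $u_1$ by (2.1). ∎

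### 2.2. Existence

**Theorem 2.5.** *Every nonzero smooth representation $V$ of $G$ contains a good representation of some $G_{x,0+}$.*

*Proof.* For $t\ge0$, call $(M,x,t)$ *present* if $V$ contains $i_M(\mu)\in\mathrm{Irr}(G_{x,t+})$ for a good cuspidal $\mu$. Since $V$ is smooth, a trivial representation provides such a triple. Fix one with $\dim M$ maximal, and put $\mathcal F=\mathcal F_M(x)$.

Among the present triples $(M,y,t)$ with $y\in\mathcal F$, the infimum of $t$ is attained. Indeed, $A_M$ acts cocompactly on $\mathcal F$, so we can take a minimizing sequence $(y_n,t_n)$ converging to some $(y,t)$. For large $n$, we have $M_{t_n+}=M_{t+}$ and $G_{y,t+}\subset G_{y_n,t_n+}$. Lemma 1.1(1) then shows that $(M,y,t)$ is present.

Suppose that the minimum $t$ is positive and is attained at $x$ by $\eta$. Let $W\subset V$ be the sum of the isotypic parts for the $G_{x,0}$-conjugates of $\eta$. Choose a parabolic $P_1$, possibly $G$, minimal subject to $W^{U_{1,x,t}}\ne0$. Choose a conjugate $\eta'$ of $\eta$ with $e_{\eta'}W^{U_{1,x,t}}\ne0$. By Proposition 2.2(a), an adapted Levi factor $M_1$ of $P_1$ splits $\eta'$.

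Take an irreducible $M_{1,x,t}$-module $\mu_1\subset W^{U_{1,x,t}}$ with $e_{\eta'}\mu_1\ne0$. It is cuspidal by minimality. It is good, because its restriction to $M_{1,x,t+}$ contains $\eta'^{U_{1,x,t+}}$, which is good by Corollary 2.4(1). Moreover, $e_{\bar U_{1,x,t+}}\mu_1\ne0$.

Move slightly from $x$ to $y\in\mathcal F_{M_1}(x)$ in a regular direction for $P_1$, taking $y=x$ if $P_1=G$. By (B3) and Lemma 1.1(1), $V$ contains $i_{M_1}(\mu_1)\in\mathrm{Irr}(G_{y,t})$. Since $G_{y,t}=G_{y,t_1+}$ for some $t_1<t$, the triple $(M_1,y,t_1)$ is present.

By Corollary 2.4(2) and the maximality of $\dim M$, we have $M_1={}^gM$ with $g\in G_{x,0}$. Then $(M,g^{-1}y,t_1)$ is present and $g^{-1}y\in\mathcal F$, a contradiction. ∎

### 2.3. Intertwining

**Lemma 2.6.** *Let $x\ne y$ lie on a line with Levi $L$, and let $U$ be the radical of its end beyond $y$. Let $\eta=i_L(\nu)\in\mathrm{Irr}(G_{x,t})$. Every nonzero $(G_{x,t}\cap G_{y,t})$-equivariant map out of $\eta$ is injective on $\eta^{\bar U_{x,t}}\cong\nu$.*

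*Proof.* This subspace is irreducible under $L_{x,t}=L_{y,t}$, and it generates $\eta$ under $U_{x,t}\subset G_{y,t}$. ∎

**Theorem 2.7.** *Let $x\ne y$. If good representations $\theta$ of $G_{x,t}$ and $\theta'$ of $G_{y,t}$ intertwine, then some line through $x$ and $y$ splits both, with the same representation $\nu$ of its Levi.*

*Proof.* We use descending induction on the jumps at $x$ and $y$. The claim is clear when both representations are trivial. Let $\phi:\theta\to\theta'$ be a nonzero intertwiner. It induces a nonzero map between constituents $\eta,\eta'$ at level $t+$. By induction, a line through $x$ and $y$ splits $\eta$. Let $\xi'$ be its end behind $x$, with radical $\bar U$.

By Lemma 2.6, $\phi(\eta^{\bar U_{x,t+}})\ne0$. This space is fixed by $\bar U_{y,t}\subset\bar U_{x,t+}$, so $\xi'\in\Xi(\theta')$. By Proposition 2.2(a), a line through $y$ with end $\xi'$ splits $\theta'$. This line contains $x$. By Lemma 2.6 with the roles exchanged, its other end $\xi$ lies in $\Xi(\theta)$.

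In the same way, a line through $x$ with end $\xi$ splits $\theta$ and contains $y$, and its other end lies in $\Xi(\theta')$. This last line splits both representations. Lemma 2.6 identifies the two representations of its Levi. ∎

## 3. Decomposition and gluing

### 3.1. Wild classes

From now on, good representations are taken at level $0+$. Write a good $\eta\in\mathrm{Irr}(G_{x,0+})$ as $i_M(\mu)$ with $\mu$ cuspidal. By Corollary 2.4, $\mu$ is good, and the conjugacy class of $(M,\mathcal F_M(x),\mu)$ depends only on $\eta$. This is the *wild class* of $\eta$; the flat is a point of the reduced building of $M$.

For a wild class $\mathfrak w$, let $\epsilon_x=\epsilon_x^{\mathfrak w}$ be the sum of the $e_\eta$ over all good $\eta\in\mathrm{Irr}(G_{x,0+})$ of class $\mathfrak w$. The sum is finite, since Lemma 1.2(2) bounds the depth of these $\eta$.

**Proposition 3.1.** *Good representations that intertwine have the same class. For $z\in[x,y]$,*
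$$\epsilon_x\epsilon_z\epsilon_y=\epsilon_x\epsilon_y. \tag{3.1}$$

*Proof.* The first claim follows from Theorem 2.7, Corollary 2.4(1) and Lemma 1.2(1).

For (3.1), assume that $z$ is an interior point. Suppose $e_\eta e_\zeta e_{\eta'}\ne0$, where $\eta,\eta'$ are good of class $\mathfrak w$ at $x,y$, and $\zeta\in\mathrm{Irr}(G_{z,0+})$ is arbitrary. All three idempotents commute with $G_{x,0+}\cap G_{y,0+}\subset G_{z,0+}$, so $\eta$ and $\eta'$ intertwine. By Theorem 2.7, both come from one $\nu$ along a common line.

The representation $\zeta$ intertwines with each of them. By Lemma 2.6, $\zeta^{\bar U_{z,0+}}$ contains $\nu$, and $\zeta^{U_{z,0+}}\ne0$. Hence $\zeta=i_L(\nu)$ is good of class $\mathfrak w$. This proves $\epsilon_x(1-\epsilon_z)\epsilon_y=0$. ∎

These are identities between $\Lambda$-valued measures, so they hold over $R$. Let $\mathrm{Rep}_R^{\mathfrak w}(G)$ consist of the $V$ with $V=\sum_x\epsilon_x^{\mathfrak w}V$.

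**Theorem 3.2.** *We have $\mathrm{Rep}_R(G)=\prod_{\mathfrak w}\mathrm{Rep}_R^{\mathfrak w}(G)$. An object of $\mathrm{Rep}_R^{\mathfrak w}(G)$ killed by every $\epsilon_x^{\mathfrak w}$ is zero.*

*Proof.* A nonzero $V$ has a simple subquotient, on which $R$ acts through a field. After extending scalars, Theorem 2.5 shows that $\epsilon_x^{\mathfrak w}V\ne0$ for some $x$ and $\mathfrak w$.

Put $V^{\mathfrak w}=\sum_x\epsilon_x^{\mathfrak w}V$. It is $G$-stable, and Proposition 3.1 shows that $\epsilon_y^{\mathfrak w'}$ kills it for $\mathfrak w'\ne\mathfrak w$. Thus all the idempotents kill $V/\sum V^{\mathfrak w}$ and each $V^{\mathfrak w}\cap\sum_{\mathfrak w'\ne\mathfrak w}V^{\mathfrak w'}$. These modules therefore vanish. ∎

### 3.2. A subdivision of the building

Subdivide each apartment by the hyperplanes $\psi=\psi'$ and $\psi=s$. Here $\psi,\psi'$ are affine roots with different gradients, and $s$ is $0$ or a jump of $Z_t$. By (MP2), this is a locally finite arrangement. It defines a $G$-stable decomposition of $\mathcal B$ into open convex *cells*, with finitely many orbits, independent of $\mathfrak w$.

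The set of groups $\{G_{y,t}\}_{t>0}$ is constant on each cell $\sigma$. Hence so are the group $G_\sigma^+=G_{y,0+}$, its good representations, and the idempotent $\epsilon_\sigma=\epsilon_y$. Write $\sigma\le\tau$ if $\sigma\subset\bar\tau$.

Fix a representative $(M,\mathcal F,\mu)$ of $\mathfrak w$, and put $\eta_y=i_M(\mu)\in\mathrm{Irr}(G_{y,0+})$ for $y\in\mathcal F$.

**Lemma 3.3.** *The flat $\mathcal F$ is a union of cells.*

*Proof.* Let $y\in\mathcal F$, and let $y'\ne y$ lie in the same cell. Then $\eta_y$ is good at both points, so the direction $w$ from $y$ to $y'$ lies in $D(\eta_y)$ by Theorem 2.7. By Proposition 2.2(b), $w\in u\mathbb S_M$ with $u\in G_{y,0}$. Since $u$ fixes the cell, we get $w\in\mathbb S_M$, and so $y'\in\mathcal F$. ∎

**Lemma 3.4.** *Let $\sigma\le\tau$, and let $\eta'$ be good of class $\mathfrak w$ at $\tau$. Then $\eta'|_{G_\sigma^+}$ is multiplicity free, and its constituents are good of class $\mathfrak w$ and conjugate under $G_\tau^+$. In particular, $\epsilon_\tau=\epsilon_\sigma\epsilon_\tau=\epsilon_\tau\epsilon_\sigma$.*

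*Proof.* After conjugation, we may assume $\tau\subset\mathcal F$ and $\eta'=\eta_\tau$. Then $\sigma\subset\mathcal F$. Take a line in $\mathcal F$ going from $\sigma$ into $\tau$. It has some Levi $L$, and $\eta_\sigma$, $\eta_\tau$ both come from $\nu=i_M^L(\mu)$. By (B3), $G_\sigma^+$ is normal in $G_\tau^+$, and both groups have the same intersection with $\bar U$. The $\bar U$-invariants of $\eta_\tau$ form a single copy of $\nu$. So $\eta_\sigma$ occurs exactly once, and Clifford theory finishes the proof. ∎

### 3.3. Coefficient systems

A *coefficient system* is a $G$-equivariant family of smooth $R[G_\sigma]$-modules $E_\sigma=\epsilon_\sigma E_\sigma$, with transitive maps $E_\tau\to E_\sigma$ for $\sigma\le\tau$. It is *cartesian* if each such map is an isomorphism onto $\epsilon_\tau E_\sigma$.

**Proposition 3.5.** *The functor $V\mapsto(\epsilon_\sigma V)_\sigma$ is an equivalence from $\mathrm{Rep}_R^{\mathfrak w}(G)$ to the category of cartesian coefficient systems.*

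*Proof.* The functor has the left adjoint $E\mapsto V_E=\varinjlim_\sigma E_\sigma$. Write $E_x$ for the module of the cell of $x$. We show that $E_y\to\epsilon_yV_E$ is bijective.

The star $\mathrm{st}(\rho)=\bigcup_{\tau\ge\rho}\tau$ of a cell is open and convex. For $x,y\in\mathrm{st}(\rho)$, let $\pi_{yx}$ be the composite $E_x\subset E_\rho\xrightarrow{\epsilon_y}E_y$. It is independent of $\rho$, as one sees by passing to the largest common face of the two cells. By (3.1), $\pi_{yx}=\pi_{yz}\pi_{zx}$ for $z\in[x,y]$. Subdividing segments therefore defines $\pi_{yx}$ for all $x,y\in\mathcal B$.

We claim that
$$\pi_{yz'}=\pi_{yz}|_{E_{z'}}\quad\text{for $z'$ near $z$.} \tag{3.2}$$
This is clear if $z=y$. Otherwise, work in an apartment containing $y$ and the cell of $z'$. Choose points $y=w_0,w_1,\dots,w_n=z$ on the segment, with consecutive points in a common star. We can arrange that, for $0<i<n$, every hyperplane of the arrangement through $w_i$ contains the segment. Let $w_i'$ be the corresponding points of $[y,z']$.

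For $0<i<n$, the points of $(w_i,w_{i+1}']$ close to $w_i$ lie in the same cell as $w_i'$. Indeed, both lie in the star of $w_i$, and both have the sign of $z'$ with respect to every hyperplane through $w_i$. By (3.1) and Lemma 3.4,
$$\epsilon_{w_i}\epsilon_{w'_{i+1}}=\epsilon_{w'_i}\epsilon_{w'_{i+1}}.$$
This also holds for $i=0$. So $\pi_{w_iw_{i+1}}$ restricts to $\pi_{w_i'w_{i+1}'}$, and composing proves (3.2).

By (3.2), the maps $\pi_{yz}$ define a map $V_E\to E_y$ that is the identity on $E_y$. Hence $E_y\to V_E$ is injective. By (3.1), $\epsilon_y\epsilon_z=\epsilon_{w_0}\cdots\epsilon_{w_n}$. So $\epsilon_y$ acts on the image of $E_z$ through $\pi_{yz}$, and $\epsilon_yV_E=E_y$.

Thus the unit of the adjunction is an isomorphism. The counit becomes one after applying any $\epsilon_y$, so it is an isomorphism by Theorem 3.2. ∎

### 3.4. Removing the wild part

We define a category $\widetilde{\mathcal I}$. Its objects are the pairs $(\sigma,\eta)$, where $\eta$ is a $\Lambda$-model of a good representation of $G_\sigma^+$ of class $\mathfrak w$. A morphism $(\tau,\eta')\to(\sigma,\eta)$ is a pair $(g,\iota)$ such that

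- $g\in G$ and $\sigma\le g\tau$;
- $\iota$ generates the module $\mathrm{Hom}_{G_\sigma^+}(\eta,{}^g\eta')$, which is required to be nonzero and then has rank one by Lemma 3.4.

We identify $(g,\iota)$ with $(gk,\eta'(k)^{-1}\iota)$ for $k\in G_\tau^+$. Composition is given by $(g,\iota)(g',\iota')=(gg',\iota'\iota)$.

The group $\Lambda^\times$ acts freely on morphisms; let $\mathcal I$ be the quotient category. The automorphism group of $(\sigma,\eta)$ in $\mathcal I$ is $\mathsf J=J/G_\sigma^+$, where $J=\mathrm{Stab}_{G_\sigma}(\eta)$. In $\widetilde{\mathcal I}$ it is the usual central extension $\widetilde{\mathsf J}$ of Clifford theory.

For a morphism $f:\mathbf t\to\mathbf s$ in $\widetilde{\mathcal I}$, put $\mathsf U_f=\{a\in\mathrm{Aut}(\mathbf s):af=f\}$. A functor $X:\widetilde{\mathcal I}\to\mathrm{Mod}_R$ is *genuine* if $\Lambda^\times$ acts by scalars. It is *cartesian* if every $X(f)$ is an isomorphism onto $X(\mathbf s)^{\mathsf U_f}$.

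**Theorem 3.6.** *The assignment $X(\sigma,\eta)=\mathrm{Hom}_{G_\sigma^+}(\eta,V)$ is an equivalence from $\mathrm{Rep}_R^{\mathfrak w}(G)$ to the category of genuine cartesian functors on $\widetilde{\mathcal I}$.*

*Proof.* A morphism $(g,\iota)$ acts by $h\mapsto g\circ h\circ\iota$. The same formula attaches a genuine functor to any coefficient system. Conversely, a genuine functor gives $E_\sigma=\bigoplus_\eta\eta\otimes X(\sigma,\eta)$, on which $G$ acts through the isomorphisms of $\widetilde{\mathcal I}$. The transition maps are $\iota(v)\otimes h\mapsto v\otimes X(1,\iota)h$. They are well defined by Lemma 3.4, and the two constructions are inverse.

Let $f=(1,\iota):(\tau,\eta')\to(\sigma,\eta)$. By Lemma 3.4, $\eta'$ is induced from the representation $\iota(\eta)$ of $J\cap G_\tau^+$. This extension of $\eta$ defines a lift of $(J\cap G_\tau^+)/G_\sigma^+$ to $\widetilde{\mathsf J}$, and the lift is exactly $\mathsf U_f$. Frobenius reciprocity gives
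$$\mathrm{Hom}_{G_\tau^+}(\eta',E_\sigma)=X(\sigma,\eta)^{\mathsf U_f}.$$
So the two cartesian conditions agree, and Proposition 3.5 applies. ∎

## 4. The finite groups and the Weil extension

### 4.1. Root groups

Fix $x$ and a good $\eta=i_M(\mu)$ with $\mu$ cuspidal. Put $J=\mathrm{Stab}_{G_x}(\eta)$, and define $\mathsf J$ and $\widetilde{\mathsf J}$ as above.

Let $w=\log\xi\in D(\eta)$ and $u\in J\cap U_{\xi,0}$. An operator on $\eta$ implementing $u$ acts on $\eta^{U_{\xi,0+}}$ by a scalar, by Schur's lemma. Let $\kappa(u)$ be the one for which this scalar is $1$. The pairs $(u,\kappa(u))$ define a finite $p$-group $\mathsf U_w\subset\widetilde{\mathsf J}$ that meets the scalars trivially. By (B2), it depends only on $w$. By (B1), (B2) and (2.1), it permutes the antipodes of $w$ in $D(\eta)$ simply transitively.

Suppose that $w$ is the direction from a cell $\sigma$ into a cell $\tau$, and that $f=(1,\iota)$ is as in Section 3.4. Then $\mathsf U_f=\mathsf U_w$. Indeed, $G_\tau^+=U_{\xi,0}G_\sigma^+$, and $e_{U_{\xi,0}}$ is nonzero on $\iota(\eta^{U_{\xi,0+}})$.

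For each ray $a$ of $A_M$-weights in $\mathrm{Lie}(G)$, let $U_a$ be the corresponding unipotent group. Let $\mathsf U_a\subset\widetilde{\mathsf J}$ be the lift of $J\cap U_{a,0}$. It does not depend on the $\xi\in\partial_M$ used to define it, since the nonzero maps in Lemma 1.2(3) commute with the operators in question. Put $\Phi=\{a:\mathsf U_a\ne1\}$ and $\mathsf X=\langle\mathsf U_a\rangle$.

**Lemma 4.1.** *The set $\Phi$ is the system of root rays of a finite reflection group, and $(\mathsf U_a)_{a\in\Phi}$ is an RGD system in $\mathsf X$ in the sense of [AB08, Section 7.8]. For $w\in\mathbb S_M$, we have $\mathsf U_w=\prod_{a(w)>0}\mathsf U_a$.*

*Proof.* Let $MU$ be a parabolic. Suppose $u_1u_2\in J$ with $u_1\in\bar U_0$ and $u_2\in U_0$. Then ${}^{u_2}\eta={}^{u_1^{-1}}\eta$ has invariants $\mu$ under both $U_{0+}$ and $\bar U_{0+}$. So it equals $\eta$, and $u_1,u_2\in J$. Varying $U$ gives the factorization into the $\mathsf U_a$. The commutator relations then follow from those of $G$.

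It remains to find the reflections. Let $L\supset M$ be the Levi subgroup with weights $\pm a$, and put $\nu=i_M^L(\mu)$. For $L$, the sphere of $M$ consists of two points $\pm w$. By Proposition 2.2(b) for $L$, the group $\mathsf U_{\pm a}$ fixes $\pm w$ and acts simply transitively on the rest of $\Omega_a=D(\nu)$.

So for $1\ne u\in\mathsf U_a$, some $m\in\mathsf U_{-a}u\mathsf U_{-a}$ exchanges $w$ and $-w$. By (B2), $m$ has a representative in $L_{x,0}\cap J$ that normalizes $M$. This representative acts nontrivially on $\mathcal F_M(x)$ and fixes the hyperplane $\mathcal F_L(x)$. Hence it acts as a reflection, and it permutes the $\mathsf U_b$ accordingly. The remaining axioms are immediate. ∎

By Proposition 2.2(b), $\mathsf X$ contains every $\mathsf U_w$. Its image in $\mathsf J$ is therefore the group $\mathsf J^+$ of the introduction.

### 4.2. The extension

Put $\mathsf U=\mathsf U_w$ for a regular $w\in\mathbb S_M$, and $\mathsf U=1$ if $M=G$.

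**Theorem 4.2.** *The group $\mathsf X$ has a split BN-pair with Borel subgroup $\mathsf H\ltimes\mathsf U$, where $\mathsf H$ has order prime to $p$, and $\mathsf U$ is a Sylow $p$-subgroup. The map $\mathsf X\to\mathsf J^+$ is an isomorphism. Thus the operators $\kappa(u)$ define an extension $\kappa$ of $\eta$ to $J^+$.*

*Proof.* The operators $\kappa(u)$ and $\eta(k)$ have $p$-power order, and $\dim\eta$ is a power of $p$. Taking determinants shows that the scalars in $\mathsf X$ form a finite $p$-group. In particular, $\mathsf X$ is finite.

By Lemma 4.1 and [AB08, Section 7.8], $\mathsf X$ has a split BN-pair. Its torus $\mathsf H$ is generated by the subgroups $\mathsf H_a=\mathsf H\cap\mathsf X_a$, where $\mathsf X_a=\langle\mathsf U_a,\mathsf U_{-a}\rangle$. These subgroups are normal in $\mathsf H$.

Let $\mathsf Z$ be the kernel of the action of $\mathsf X_a$ on $\Omega_a$. It normalizes $\mathsf U_{\pm a}$, which act faithfully, so it is central in $\mathsf X_a$. The set $\Omega_a$ is a finite Moufang set. By the classification of these ([HKS72], [Shu72]), $\mathsf X_a/\mathsf Z$ is sharply 2-transitive, or is $\mathrm{PSL}_2$, $\mathrm{PSU}_3$, a Suzuki group or a group of Ree type in its natural action. In every case, a two-point stabilizer has order prime to $p$.

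Hence $Q=\mathsf U_a\times\mathsf Z_p$ is a Sylow $p$-subgroup of $\mathsf X_a$, where $\mathsf Z_p$ is the $p$-part of $\mathsf Z$. Consider the transfer $\mathsf X_a\to\mathsf Z_p$ attached to the projection $Q\to\mathsf Z_p$. On $\mathsf Z_p$ it is a power map of exponent prime to $p$.

A nontrivial element of $\mathsf U_a$ has a unique fixed point in $\Omega_a$, so any conjugate of it that lies in $Q$ lies in $\mathsf U_a$. The transfer therefore kills $\mathsf U_a$, whose conjugates generate $\mathsf X_a$. It follows that $\mathsf Z_p=1$.

So each $\mathsf H_a$, and hence $\mathsf H$, has order prime to $p$. By the Bruhat decomposition, $[\mathsf X:\mathsf H\mathsf U]\equiv1\pmod p$. Thus $\mathsf U$ is a Sylow $p$-subgroup. It contains every central $p$-subgroup and meets the scalars trivially, so $\mathsf X$ contains no nontrivial scalar. ∎

We also need the Howlett-Lehrer theorem [HL94] for $\mathsf J^+$, and we recall the argument.

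**Lemma 4.3.** *Let $\mathsf L\mathsf U'$ and $\mathsf L\mathsf V$ be parabolic subgroups of $\mathsf J^+$ with the same Levi factor. For every complex representation $X$, the idempotent $e_{\mathsf U'}$ is injective on $X^{\mathsf V}$.*

*Proof.* By induction on the rank of $\mathsf L$, the kernel is a cuspidal $\mathsf L$-module. Factor $e_{\mathsf U'}$ along a minimal gallery of parabolics with Levi factor $\mathsf L$. This reduces us to opposite maximal parabolics and a cuspidal submodule $X_0\subset X^{\mathsf V}$ killed by $e_{\mathsf U'}$.

An element $1\ne u\in\mathsf U'$ lies in $\mathsf L\mathsf Vn\mathsf L\mathsf V$ for a Weyl representative $n\notin\mathsf L$. We have $e_{\mathsf V}nX_0=n\,e_{n^{-1}\mathsf Vn}X_0$. If $n^{-1}\mathsf Vn$ meets $\mathsf L$ nontrivially, this vanishes by cuspidality. Otherwise $n^{-1}\mathsf Vn=\mathsf U'$, and it vanishes again. Hence $0=e_{\mathsf V}e_{\mathsf U'}v=v/|\mathsf U'|$ for all $v\in X_0$. ∎

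## 5. Blocks

### 5.1. Finiteness up to equivalence

**Theorem 5.1.** *For fixed $G$, the categories $\widetilde{\mathcal I}$ with their $\Lambda^\times$-actions fall into finitely many equivalence classes. Hence so do the categories $\mathrm{Rep}_R^{\mathfrak w}(G)$.*

*Proof.* By Lemma 3.3, there are finitely many pairs $(M,\mathcal F)$ up to conjugacy, so we may fix one. Let $A\subset A_M$ and $A_0\subset A_G$ be the lattices obtained by evaluating cocharacters at a uniformizer.

Every object is isomorphic to some $(\sigma,\eta_\sigma)$ with $\sigma\subset\mathcal F$, and there are finitely many such $\sigma$ modulo $A$. The morphism sets of $\mathcal I$ are $A_0$-stable subsets of $\{g:\sigma\le g\tau\}/G_\tau^+$, which has finitely many $A_0$-orbits. Composition is induced by multiplication in $G$. So there are finitely many possibilities for a skeleton of $\mathcal I$.

The extension $\widetilde{\mathcal I}$ is pulled back from $\mathcal K=\widetilde{\mathcal I}/A_0$, whose skeleton is finite modulo $\Lambda^\times$. We construct a multiplicative function $\delta$ on the morphisms of this skeleton, with values in $\Lambda^\times$, such that $\delta(cf)=c^n\delta(f)$ for a bounded $n\ge1$. The morphisms with $\delta=1$ then form an extension by the $n$-th roots of unity that induces $\mathcal K$. There are finitely many such extensions, so this will prove the theorem.

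*Step 1: standard morphisms.* Fix $P=MU$, write $U_\sigma=U\cap G_\sigma^+$, and identify each $\eta_\sigma^{U_\sigma}$ with $\mu$. Let $\sigma\le\tau$ lie in $\mathcal F$, and let $\iota:\eta_\sigma\to\eta_\tau$ be a generator. Over any residue field of $\Lambda$, take $0\ne v\in\eta_\tau^{\bar U_\tau}$. Then $e_{U_\sigma}v\in\iota(\eta_\sigma^{U_\sigma})$ by Lemma 1.1, and $e_{U_\tau}e_{U_\sigma}v=e_{U_\tau}v\ne0$. So $e_{U_\tau}\iota$ acts on $\mu$ by a unit.

Normalize this unit to $1$. The resulting morphisms satisfy $f_{\sigma\tau}f_{\tau\rho}=f_{\sigma\rho}$. They commute with the isomorphisms $(\sigma,\eta_\sigma)\to(a\sigma,\eta_{a\sigma})$, for $a\in A$, that are the identity on $\mu$. Since $A/A_0$ acts freely on cells, we can transport them to morphisms $g_{\sigma\tau}$ of the skeleton of $\mathcal K$, with
$$g_{\sigma\tau}g_{\tau\rho}=g_{\sigma\rho},\qquad g_{a\sigma,a\tau}=g_{\sigma\tau}.$$
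By Lemma 3.4, every composable pair of morphisms is isomorphic to a pair $(g_{\sigma\tau},g_{\tau\rho})$.

*Step 2: comparing standard morphisms.* Let $N$ be the stabilizer of $(M,\mathcal F,\mu)$ in $G$. The arrows $g_{\sigma\tau}$ and $g_{\sigma'\tau'}$ are isomorphic if and only if $(\sigma',\tau')\in N(\sigma,\tau)$. Indeed, an isomorphism gives $h\in G$ carrying $(\sigma,\tau,\eta_\tau)$ to $(\sigma',\tau',\eta_{\tau'})$. By Corollary 2.4(2), we can move $h$ into $N$ using an element that fixes $\bar\tau'$ pointwise. The converse is clear.

Let $\bar N$ be the group of isometries of $\mathcal F$ induced by $N$, modulo translations by $A$. Its order is bounded.

*Step 3: averaging.* Let $m$ be a common multiple of the orders of the automorphism groups of $\mathcal K$ modulo scalars; we can choose it independently of $\mu$. On each automorphism group, $s\mapsto s^m\in\Lambda^\times$ is a homomorphism, being a power of the transfer.

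If $f=s\,g_{\sigma\tau}s'$ with automorphisms $s,s'$, put $\delta_{\sigma\tau}(f)=s^ms'^m$. This is well defined, because $sgs'=g$ implies $s^mgs'^m=g$. Now put
$$\delta(f)=\prod_{h\in\bar N}\delta_{h\sigma,h\tau}(f).$$
By Step 2, this is independent of $(\sigma,\tau)$. By Step 1, it is multiplicative. Finally, $\delta(cf)=c^{m|\bar N|}\delta(f)$. ∎

### 5.2. Bernstein components

Call an irreducible complex representation of $G_x^1$ *good* if its restriction to $G_{x,0+}$ has good constituents.

**Proposition 5.2.** *The irreducible representations of $G$ containing a given good $\tau$ lie in one Bernstein component $\mathfrak s(\tau)$. If $P=LU$ is minimal subject to $\tau^{U_{x,0}}\ne0$, then $\mathfrak s(\tau)$ is supported on $L$.*

*Proof.* Choose $\eta\subset\tau$ with $e_\eta\tau^{U_{x,0}}\ne0$. By Proposition 2.2(a), we can choose $L$ so that $\eta=i_L(\nu)$. Let $\rho\subset\tau^{U_{x,0}}$ be an irreducible $L_x^1$-module with $e_\eta\rho\ne0$. It is good for $L$. By minimality, $\rho^{N_{x,0}}=0$ for the radical $N$ of every proper parabolic of $L$.

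Let $\tilde\rho$ be an irreducible representation containing $\rho$ of the stabilizer $\widetilde K$ of $x$ in the reduced building of $L$. Suppose that an element of $L\setminus\widetilde K$ intertwines $\tilde\rho$. The first step in the proof of Theorem 2.7, applied to $L$ with $t=0$, then gives a nonzero vector fixed by some $N_{x,0}$. This is impossible. So $\mathrm{cInd}_{\widetilde K}^L\tilde\rho$ is irreducible and supercuspidal, and $\rho$ is a type for its inertial class by [BK98, (5.4)].

It remains to show that $V\supset\tau$ implies that the Jacquet module $V_U$ contains $\rho$. We may assume $P\ne G$. For $y$ on a ray from $x$ in $\mathcal F_L(x)$, in a regular direction $w$ for $P$, put
$$V(y)=e_{U_{y,0+}}e_{\bar U_{y,0+}}e_\nu V.$$
For $y\ne x$ near $x$, (B3) and Lemma 1.1 show that $\rho'=e_{U_{y,0+}}e_{\bar U_{y,0+}}\rho$ is isomorphic to $\rho$, and that $0\ne e_\nu\rho'\subset V(y)$.

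For $y'$ beyond $y$, the idempotent $e_{U_{y',0+}}$ maps $V(y)$ into $V(y')$. The kernel of $V\to V_U$ is the union of the kernels of these idempotents. So it suffices to prove injectivity on $V(y)$ when $y,y'$ are close to a point $z$ and on opposite sides of it.

Put $\eta_z=i_L(\nu)\in\mathrm{Irr}(G_{z,0+})$. By Theorem 4.2, its isotypic part is $\kappa\otimes X$ for a representation $X$ of $\mathsf J^+$. We have $U_{y,0+}=U_{z,0+}$, $\bar U_{y,0+}=\bar U_{z,0}$ and $U_{y',0+}=U_{z,0}$. The normalization of $\kappa$ gives
$$V(y)\subset\eta_z^{U_{z,0+}}\otimes X^{\mathsf U_{-w}}.$$
On this space, $e_{\eta_z}e_{U_{z,0}}$ is a nonzero multiple of $1\otimes e_{\mathsf U_w}$. It is injective by Lemma 4.3. ∎

### 5.3. Linkage

Let $\Lambda\subset R\subset\mathbb C$. Call $\mathfrak s(\tau)$ and $\mathfrak s(\tau')$ *linked* if $\tau$ and $\tau'$ are good and lie in one block of some $R[G_x^1]$.

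**Theorem 5.3.** *A set $\mathcal U$ of Bernstein components comes from a direct factor of $\mathrm{Rep}_R(G)$ if and only if it is closed under linkage. The factor is determined by $\mathcal U$.*

*Proof.* By Theorem 3.2, we may work inside one wild class. Let $e_x^{\mathcal U}$ be the sum of the central idempotents of the good $\tau\in\mathrm{Irr}(G_x^1)$ of this class with $\mathfrak s(\tau)\in\mathcal U$. Then $\mathcal U$ is closed under linkage exactly when every $e_x^{\mathcal U}$ has coefficients in $R$.

Let $z$ be a central idempotent of $\mathrm{Rep}_R^{\mathfrak w}(G)$. Over $\mathbb C$, it is the projector onto some set $\mathcal U$. By Proposition 5.2, $z\epsilon_x=e_x^{\mathcal U}$ in the Hecke algebra. So $e_x^{\mathcal U}$ has coefficients in $R$. Since the modules $\mathcal H_R(G)\epsilon_x$ generate the category, these identities also determine $z$.

Conversely, suppose that every $e_x^{\mathcal U}$ has coefficients in $R$. Proposition 5.2 gives $e_x^{\mathcal U}(\epsilon_y-e_y^{\mathcal U})=0=(\epsilon_y-e_y^{\mathcal U})e_x^{\mathcal U}$ for all $x,y$. The proof of Theorem 3.2 then splits the category accordingly. ∎

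Each wild class contains finitely many good $\tau$ up to conjugacy, and hence finitely many blocks. By Theorem 5.1, the blocks of $\mathrm{Rep}_R(G)$ fall into finitely many equivalence classes.

**Theorem 5.4.** *Let $\mathfrak w=[M,\mathcal F_M(x),\mu]$.*

1. *Every block of $\mathrm{Rep}_\Lambda^{\mathfrak w}(G)$ contains a component $[M,\pi]$, where $\pi$ is supercuspidal and contains $\mu$.*
2. *The components $[M,\pi]$ and $[M,\pi']$ lie in the same block if $\pi$ and $\pi'$ contain representations of $M_x^1$ that lie over $\mu$ and belong to one $\Lambda$-block.*
3. *If $\mathrm{Stab}_{M_x^1}(\mu)/M_{x,0+}$ has order prime to $p$, then $\mathrm{Rep}_\Lambda^{\mathfrak w}(G)$ is a block.*

*Proof.* By Osima's theorem [Nav98, Corollary 3.8], applied to every prime $\ell\ne p$, a central idempotent in the group algebra over $\Lambda$ of a finite group is supported on $p$-elements.

(1) Let $\mathcal U$ be a block. Choose $y\in\mathcal F_M(x)$ such that $e=e_y^{\mathcal U}$ does not annihilate $\eta=\eta_y$, and work in a finite quotient of $G_y^1$. Let $\mathrm{St}$ be the Steinberg representation of $\mathsf J^+$. Its restriction to $\mathsf U$ is the regular representation. Since $\mathsf U$ is a Sylow subgroup, the character of $\mathrm{St}$ vanishes on all nontrivial $p$-elements. Hence
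$$\mathrm{tr}\bigl(e\mid\mathrm{Ind}_{J^+}^{G_y^1}(\kappa\otimes\mathrm{St})\bigr)=\frac{\dim\mathrm{St}}{|\mathsf J^+|}\,\mathrm{tr}\bigl(e\mid\mathrm{Ind}_{G_{y,0+}}^{G_y^1}\eta\bigr)>0.$$
So some $\tau$ with $\mathfrak s(\tau)\in\mathcal U$ contains $\kappa\otimes\mathrm{St}$.

Let $P=MU$ correspond to $\mathsf U$. A nonzero vector of $\eta^{U_{y,0+}}\otimes\mathrm{St}^{\mathsf U}$ is fixed by $J\cap U_{y,0}$. Its translates by distinct cosets in $U_{y,0}$ lie in distinct isotypic parts, so its average over $U_{y,0}$ is nonzero. By Corollary 2.4(2), no smaller parabolic has a radical with nonzero invariants. Proposition 5.2 and its proof now give $\mathfrak s(\tau)=[M,\pi]$ with $\pi\supset\mu$.

(2) Let $b$ be the block idempotent of $\Lambda[M_x^1]$, and put $Q=\mathcal H_\Lambda(M)b$. As in Proposition 5.2, each irreducible $\rho$ in $b$ is a type for a supercuspidal class $\pi_\rho$ of $M$. Let $b'$ be the sum of the idempotents of those $\rho$ with $[M,\pi_\rho]\in\mathcal U$.

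The projector of $\mathcal U$ acts on the parabolic induction of $Q\otimes\mathbb C$ through right multiplication by $b'$, and it preserves the parabolic induction of $Q$. Evaluating at $1\in G$ shows that $Qb'\subset Q$. So $b'$ has coefficients in $\Lambda$, and it equals $0$ or $b$.

(3) All $p$-elements of the stabilizer of $\mu$ lie in $M_{x,0+}$. So $e_\mu$ is a primitive central idempotent of the stabilizer over $\Lambda$. By Clifford theory, $M_x^1$ has a single $\Lambda$-block over $\mu$. Now apply (1) and (2). ∎
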